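\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\typ}{\operatorname{typ}}
\begin{document}

\title[Rank Rigidity and Maximal Entropy]{Rank Rigidity and Measures of Maximal Entropy for Nonpositively Curved Manifolds with Finite Bowen--Margulis--Sullivan Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a rank rigidity theorem for nonpositively curved manifolds whose volume may be infinite. Let $M$ be complete, with bounded nonpositive curvature. Suppose that a Patterson--Sullivan density with minimal support has a finite Bowen--Margulis--Sullivan (BMS) measure which gives positive mass to the regular vectors. Then $M$ contains a closed rank one geodesic, or its fundamental group virtually preserves a convex product in the universal cover, or its limit set is a thick irreducible spherical building. In all three cases the normalized BMS measure has maximal entropy, and the measure of maximal entropy is unique up to displacement along flats. No periodic geodesic, duality condition or homogeneity is assumed.
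\end{abstract}
\maketitle

\section{Introduction}

Let $M=X/\Gamma$ be a complete manifold of nonpositive curvature, and let $\delta_\Gamma$ be the critical exponent of its deck group. In pinched negative curvature, Otal and Peign\'e \cite{OP} showed that a measure of maximal entropy exists exactly when the Bowen--Margulis--Sullivan (BMS) measure is finite, and that it is then unique. Liu and Liu \cite{LL} recently extended this to nonpositive curvature, assuming that $\Gamma$ is non-elementary and that $M$ contains a closed rank one geodesic. Knieper's theorem for closed manifolds \cite{Kn98} and the ergodic theory of Link and Picaud \cite{LP} rest on the same assumption. We ask which manifolds with finite BMS measure it leaves out, and whether uniqueness holds for them.

In finite volume the first question is answered by the rank rigidity theorem of Ballmann \cite{Ba85} and Burns and Spatzier \cite{BS}. If the curvature is bounded and there is no rank one geodesic, then $X$ is a product or a symmetric space. Eberlein and Heber \cite{EH} proved this under the duality condition, which says that every vector is nonwandering. Cavallucci, Lytchak and Stadler recently proved rank rigidity for geometric actions on CAT(0) spaces \cite{CLS1}. Without geodesic completeness they state it at infinity: in the absence of a rank one axis, the Tits boundary is a join or a thick irreducible spherical building \cite{CLS2}. In all these results the limit set is the whole boundary.

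In infinite volume no such alternative holds without a further assumption, as Zariski dense Schottky subgroups of $\mathrm{SL}_3(\R)$ show. For symmetric spaces, Kleiner and Leeb \cite{KL} and Quint \cite{Qu} proved rigidity under convex cocompactness. Fr\k{a}czyk and Lee \cite{FL} then showed that a Zariski dense discrete group with finite BMS measure is virtually a product of higher rank lattices and discrete subgroups of rank one factors. Their proof applies the high entropy method to the root subgroups of the ambient Lie group.

We show that finiteness of the BMS measure also forces rigidity in variable curvature, where there is no ambient group or building. Call a unit vector $v$ \emph{regular} if it is tangent to a flat whose dimension is the rank of $v$. Rank one vectors are regular, and in a symmetric space this is the usual notion. The BMS measure is the one used in \cite{Kn98,LP,LL}; see \eqref{eq:bms}.

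\begin{theorem}\label{thm:rigidity}
Let $M=X/\Gamma$ be a complete connected Riemannian manifold with $-b^2\le K\le0$ and $\delta_\Gamma>0$. Let $\sigma$ be a Patterson--Sullivan density of dimension $\delta_\Gamma$ on whose support $\Gamma$ acts minimally. Suppose that the associated BMS measure $m$ is finite and gives positive mass to the regular vectors. Then there is an integer $k$ such that the parallel set of $m$-almost every vector is a $k$-flat, and one of the following holds.
\begin{enumerate}
\item $k=1$, and $M$ contains a closed rank one geodesic.
\item $k\ge2$, and a subgroup of finite index in $\Gamma$ preserves a closed convex subset $Y_1\times Y_2\subset X$ and its splitting, with both factors unbounded.
\item $k\ge2$, and the limit set of $\Gamma$, with the angular metric, is a thick irreducible spherical building of dimension $k-1$.
\end{enumerate}
\end{theorem}

The \emph{endpoint class} of a flow-invariant measure on $T^1M$ is the measure class on $\partial X\times\partial X$ obtained from its lift under $v\mapsto(v^-,v^+)$.

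\begin{theorem}\label{thm:entropy}
Under the assumptions of Theorem~\ref{thm:rigidity}, the probability $\bar m=m/\|m\|$ has entropy $\delta_\Gamma$ and is a measure of maximal entropy. Its endpoint class is $\Gamma$-ergodic, and every measure of maximal entropy has this endpoint class. Thus two measures of maximal entropy differ only in their distribution inside the flats of $m$. If $k=1$, they are equal.
\end{theorem}

All three cases occur. They are realized by the manifolds of \cite{LL} with bounded curvature and finite BMS measure, by their products, and by lattices in simple groups of higher rank. For compact locally symmetric spaces, uniqueness is due to Knieper \cite{Kn05}. The product of a closed hyperbolic surface and a circle shows that the freedom inside flats cannot be removed. The converse implication of \cite{OP,LL} fails in higher rank: a surface group acting diagonally on $\mathbb H^2\times\mathbb H^2$ has a measure of maximal entropy and an infinite BMS measure.

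Minimality takes the place of Zariski density. Minimality and regularity are both automatic for the finite BMS measures of \cite{LL}. The lower curvature bound is used only in Lemma~\ref{lem:asymptotic}(c), which is vacuous for $k=1$. We do not know whether these three assumptions can be dropped. Our conclusion in case (3) is at infinity, as in \cite{CLS2}; we do not prove that the building bounds a totally geodesic symmetric space.

The main step of the proof is a counting argument. Finiteness of $m$ makes the geodesics issuing from a typical boundary point $\xi$ branch into about $e^{\delta_\Gamma T}$ disjoint cones by time $T$. This forces \emph{every} point of the support of $\sigma$ that is nearly antipodal to $\xi$ to be joined to $\xi$ by a $k$-flat. From this local product structure we construct chambers and apartments inside the limit set, which is not known beforehand to be convex. A second use of the count shows that the chambers branch along every facet, and this produces the Weyl group.

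Several tools come from earlier work. The limit maps and retractions of Section~\ref{sec:limit} adapt those of Papasoglu and Swenson \cite{PS} and Guralnik and Swenson \cite{GS}. Lemma~\ref{lem:theta} adapts \cite[\S5.1 and \S6]{CLS2} to the limit set. The splitting by minimal convex sets follows Leeb \cite{Le}, and Lemma~\ref{lem:isolated} is modeled on the transitivity of projectivities in generalized polygons \cite{Kr}. The uniqueness proof follows Knieper's scheme and uses the return coding of \cite{LL}.

Section~\ref{sec:prelim} fixes the setting. Section~\ref{sec:product} establishes the local product structure, and Section~\ref{sec:apartments} constructs the apartments and the Weyl group. Theorems~\ref{thm:rigidity} and~\ref{thm:entropy} are proved in Sections~\ref{sec:rigidity} and~\ref{sec:entropy}.

\section{Setting and preliminaries}\label{sec:prelim}

The hypotheses of Theorem~\ref{thm:rigidity} are assumed throughout. We fix $o\in X$ and write $\delta=\delta_\Gamma$. The limit set is $\Lambda$, the support of $\sigma$ is $\Omega$, and the geodesic flow is $\phi^t$. Convergence in $\partial X$ refers to the cone topology. The letters $c$ and $C$ in estimates denote positive constants.

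\subsection{Geometry at infinity}
We use the standard facts in \cite{Ba95,BH}. The angular metric $|p,q|=\sup_x\angle_x(p,q)$ is lower semicontinuous and makes $\partial X$ a CAT(1) space. Geodesics of length less than $\pi$ are therefore unique, and local geodesics of length at most $\pi$ are geodesics. Points at distance $\pi$ are \emph{antipodal}.

Let $b_p$ be the Busemann function which decreases toward $p$ and vanishes at $o$. As $x$ moves along a ray to $q$, the angle $\angle_x(p,q)$ increases to $|p,q|$, so the slope of $b_p$ increases to $-\cos|p,q|$. If $\xi$ and $\eta$ are joined by a line, the union $P(\xi,\eta)$ of all such lines is the minimum set of $b_\xi+b_\eta$. It follows that
\begin{equation}\label{eq:parallel}
|\xi,z|+|z,\eta|\le\pi\quad\Longrightarrow\quad z\in\partial P(\xi,\eta).
\end{equation}

\begin{lemma}\label{lem:extension}
Let $\iota$ be a $1$-Lipschitz map from a round sphere of positive dimension to $\partial X$. Suppose that $\iota$ is isometric near a point $a$, and that $\iota(a)$ and $\iota(-a)$ are antipodal. Then $\iota$ is isometric.
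\end{lemma}

\begin{proof}
Meridians from $a$ to $-a$ are mapped to geodesics. The half circle from $x$ through $a$ to $-x$ is therefore mapped to a local geodesic of length $\pi$, so $\iota(x)$ and $\iota(-x)$ are antipodal. Hence $|\iota x,\iota y|\ge\pi-|y,-x|=|x,y|$.
\end{proof}

\subsection{The BMS measure and the space of flats}
The density satisfies $d\sigma_x(p)=e^{-\delta b_p(x)}d\sigma(p)$ and $\gamma_*\sigma_x=\sigma_{\gamma x}$, where $\sigma=\sigma_o$ is finite. Consequently,
\begin{equation}\label{eq:shadow}
\sigma\{p:b_p(y)\le-t\}\le C_De^{-\delta t}\qquad\text{if }\dist(y,\Gamma o)\le D.
\end{equation}
The measure $m$ is the quotient of the measure
\begin{equation}\label{eq:bms}
d\widetilde m(\xi,\eta,x)=e^{-\delta(b_\xi(x)+b_\eta(x))}\,d\mathrm{vol}_{P(\xi,\eta)}(x)\,d\sigma(\xi)\,d\sigma(\eta)
\end{equation}
on $T^1X$. Here $(\xi,\eta)$ ranges over the pairs joined by a line, and $(\xi,\eta,x)$ is the vector at $x$ pointing to $\eta$.

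Choose $k$ such that the regular vectors of rank $k$ have positive measure. The parallel set of such a vector is a $k$-flat. Let $\cF$ be the space of isometric embeddings $f:\R^k\to X$, and let $u$ be the first basis vector. We write $F_f=f(\R^k)$, $x_f=f(0)$ and $f_a=f(a+\cdot)$. The line $t\mapsto f(tu)$ runs from $\xi_f$ to $\eta_f$.

Restrict $\widetilde m$ to the vectors whose parallel set is a $k$-flat, and complete each vector to a uniformly distributed orthonormal frame of that flat. This gives a measure $\mu$ on $\cF$ which is invariant under $\Gamma$ and under the translations $f\mapsto f_a$. Its quotient by $\Gamma$ is finite.

Call $f$ \emph{typical} if the line $t\mapsto f(tu)$ has rank $k$, its endpoints lie in $\Omega$, and the following hold.
\begin{itemize}
\item[(R1)] For each neighborhood $\cU$ of $f$ and each sign, $\{t>0:f_{\pm tu}\in\Gamma\cU\}$ has positive lower density.
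\item[(R2)] For each unit vector $a$ there are $a_n\to\infty$ in $\R^k$ and $\gamma_n\in\Gamma$ with $a_n/|a_n|\to a$ and $\gamma_nf_{a_n}\to f$.
\end{itemize}
Condition (R1) holds almost everywhere by Birkhoff's theorem. Condition (R2) holds almost everywhere by Poincar\'e recurrence in a countable dense set of directions. So the typical maps have positive measure.

\subsection{Limit maps and retractions}\label{sec:limit}
Fix a nonprincipal ultrafilter, and take limits of maps into $\partial X$ pointwise along it. A \emph{limit map} is the limit of a sequence in $\Gamma$ acting on $\partial X$. It is $1$-Lipschitz for the angular metric and maps each closed invariant set into itself. We use $\pi$-convergence \cite{PS} in the form
\begin{equation}\label{eq:pi}
\gamma_n^{-1}o\to p,\quad\gamma_no\to q,\quad\gamma_nz\to z'\quad\Longrightarrow\quad|z',q|\le\pi-|z,p|.
\end{equation}
It follows by passing to the limit in $\angle_x(\gamma_ny,\gamma_nz)+\angle_y(\gamma_n^{-1}x,z)\le\pi$.

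\begin{lemma}\label{lem:retraction}
Let $f$ be typical and $S=\partial F_f$. For each $a\in S$ there is a retraction $r_a:\partial X\to S$ which is a composition of limit maps and satisfies $|r_az,a|=|z,a|$ for all $z$. The point $-r_az$ is antipodal to $z$. Moreover, $\Lambda$ is the closure of $\Gamma S$.
\end{lemma}

\begin{proof}
The sequence in (R2) satisfies $\gamma_n^{-1}o\to a$ and $\gamma_no\to-a$, so $S\subset\Lambda$. Its limit map $e_a$ fixes $S$ pointwise. Hence $|e_az,a|\le|z,a|$, while \eqref{eq:pi} gives $|e_az,-a|\le\pi-|z,a|$. Both must be equalities. By \eqref{eq:parallel}, $e_{\xi_f}$ has image $S$. The map $r_a=e_{\xi_f}e_a$ satisfies the same two inequalities, so it is the required retraction. Since it is $1$-Lipschitz, $|z,-r_az|\ge|r_az,-r_az|=\pi$.

Finally, let $\gamma_no\to q$ and $\gamma_n^{-1}o\to p$. If $z\in S$ is antipodal to $p$, then $\gamma_nz\to q$ by \eqref{eq:pi}.
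\end{proof}

\section{Local product structure}\label{sec:product}

Each statement of this section has a time-reversed version, obtained by replacing $u$ with $-u$.

\subsection{Asymptotic flats}

\begin{lemma}\label{lem:asymptotic}
Let $f$ be typical. There is $\varepsilon_1>0$ such that every $k$-flat $F'$ with $\xi_f\in\partial F'$ has the following properties.
\begin{enumerate}
\item[(a)] $F'$ is the parallel set of each of its lines ending at $\xi_f$.
\item[(b)] $\dist(f(-tu),F')\to0$ as $t\to\infty$.
\item[(c)] $\partial F'$ contains the closed $\varepsilon_1$-ball about $\xi_f$ in $\partial F_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $t_n\to\infty$ and $\gamma_n$ with $\gamma_nf_{-t_nu}\to f$. Let $P'\supset F'$ be the parallel set in (a). Shift $P'$ by $t_n$ toward $\xi_f$ and apply $\gamma_n$. These maps subconverge to an isometric embedding of $P'$ into $P(\xi_f,\eta_f)=F_f$. Its restriction to $F'$ is already onto, which proves (a). It also shows that the nonincreasing functions
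\[
d_w(t)=\dist(f(w-tu),F')
\]
tend to zero, locally uniformly in $w$. This proves (b).

We next show that the decay is exponential. Let $J\ne0$ be a stable Jacobi field along $t\mapsto f(-tu)$ which is normal to $F_f$. If $|J|$ were constant on $[0,\infty)$, then $J$ would be parallel there. Its translates by $\gamma_n$ would subconverge to a parallel Jacobi field along the whole line, normal to $F_f$, although the rank is $k$. By compactness there are $L>0$ and $\lambda<1$ with $|J(L)|<\lambda|J(0)|$ for all such $J$.

Stable Jacobi fields are the derivatives of the gradient flows of Busemann functions, and they depend continuously on their data \cite[IV.2.8 and IV.3.2]{Ba95}. So there are a relatively compact neighborhood $\cU$ of $f$ and $r>0$ with the following property. Let $g\in\Gamma\cU$ and $|w|\le r$. Let $y$ be joined to $g(w)$ by a segment of length at most $r$ whose angle with $F_g$ is at least $\pi/2-r$. Then moving $y$ and $g(w)$ a distance $L$ toward $\xi_g$ multiplies their distance by at most $\lambda$.

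Take $g=f_{-tu}\in\Gamma\cU$ with $t$ large, and let $y$ be the point of $F'$ nearest to $g(w)$. Near $x_g$ the two flats are close, and so are their tangent planes. Thus the property applies and gives $d_w(t+L)\le\lambda d_w(t)$. By (R1),
\[
d_w(t)\le Ce^{-\chi t}\qquad(|w|\le r,\ t\ge0),
\]
where $\chi>0$ depends only on $f$.

For a unit vector $w$, compare $s\mapsto f(sw-tu)$ with the geodesic of $F'$ through the projections of its points $s=0$ and $s=r$. Interpolate between them by moving these two points along segments. The resulting Jacobi fields are $O(e^{-\chi t})$ on $[0,r]$, by convexity. Since the curvature is bounded, they are $O(e^{-\chi t+Bs})$ for $s\ge0$, with $B>0$ depending only on $b$. Hence $f(sw-tu)$ stays at bounded distance from $F'$ for $0\le s\le\chi t/B$. This proves (c).
\end{proof}

\subsection{Cones and branching}
Fix a compact set $\cG$ of typical maps, with $\mu(\cG)>0$, on which Lemma~\ref{lem:asymptotic} and its time reversal hold with a common $\varepsilon_1<\pi/2$. A \emph{block} is a compact subset of $\cG$ of positive measure. The \emph{cone} of $f\in\cF$ is
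\[
U(f)=\{z\in\partial X:\angle_{x_f}(\eta_f,z)<\varepsilon\},
\]
where $\varepsilon$ is fixed by the next lemma.

\begin{lemma}\label{lem:cones}
For small $\varepsilon>0$, the following hold for all $f\in\Gamma\cG$.
\begin{enumerate}
\item[(a)] For each $R_0$ there is $R$, independent of $f$, with this property. If $g\in\cF$ satisfies $\xi_g=\xi_f$, $U(g)\cap U(f)\ne\emptyset$ and $d(f(-Tu),g(-Tu))\le R_0$ for some $T$, then $d(x_f,x_g)\le R$.
\item[(b)] A $k$-flat containing a line from $\xi_f$ to a point of $U(f)$ meets $B(x_f,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, normalize Busemann functions at $x_f$. Let $B$ be the ball in Lemma~\ref{lem:asymptotic}(c), and consider the convex functions
\[
\Psi_z=\max\Bigl\{b_z,\ \max_{a\in B}b_a\Bigr\}.
\]
If $\Psi_{\eta_f}(x)\le0$, then $x$ minimizes $b_{\xi_f}+b_{\eta_f}$, so $x\in F_f$. As $B\cup\{\eta_f\}$ positively spans $\R^k$, this forces $x=x_f$. By compactness of $\cG$, there is $\kappa>0$ such that $\Psi_{\eta_f}\ge2\kappa$ on the unit sphere about $x_f$. For small $\varepsilon\le\kappa/2$, continuity and convexity give
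\begin{equation}\label{eq:coercive}
\Psi_z(x)\ge\kappa\,d(x,x_f)\qquad\text{if }z\in U(f)\text{ and }d(x,x_f)\ge1.
\end{equation}

For (a), let $z$ lie in both cones and put $D=d(x_f,x_g)$. Each $a\in B$ lies in the boundary of both flats, so $b_a$ has the same constant slope along $f(tu)$ and $g(tu)$. Thus $|b_a(x_g)|\le R_0$. The convex function $b_{\xi_f}+b_z$ vanishes at $x_f$, and its gradient at $x_g$ has norm at most $\varepsilon$. Its value at $x_g$ is therefore at most $\varepsilon D$. Hence $\Psi_z(x_g)\le R_0+\varepsilon D$, and \eqref{eq:coercive} bounds $D$.

For (b), let $F'$ contain a line from $\xi_f$ to $z\in U(f)$. Project $f(-tu)$ to $F'$, and move a distance $t$ toward $z$ to reach a point $x$. As above, $|b_a(x)|\le\dist(f(-tu),F')$ for $a\in B$. Also $b_{\xi_f}(x)+b_z(x)\le0$, since $x$ minimizes this sum. For large $t$ we get $\Psi_z(x)<\kappa$, so $d(x,x_f)<1$.
\end{proof}

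\begin{lemma}\label{lem:branching}
For each block $\cG'$ there are $\xi\in\partial X$, $c>0$ and arbitrarily large $T$ for which one can find $f^1,\dots,f^N\in\cG'$ with $N\ge ce^{\delta T}$ such that
\[
\xi_{f^i}=\xi,\qquad f^i_{Tu}\in\Gamma\cG',\qquad\text{the cones }U(f^i_{Tu})\text{ are pairwise disjoint.}
\]
\end{lemma}

\begin{proof}
Put $\cG'_T=\{f\in\cG':f_{Tu}\in\Gamma\cG'\}$. The quotient measure is finite, so $\mu(\cG'_T)$ is bounded below along a sequence $T\to\infty$. By \eqref{eq:bms}, so is the $\sigma\otimes\sigma$-measure of the set of endpoint pairs of $\cG'_T$. The reverse Fatou lemma gives a point $\xi$ and a subsequence along which
\[
E_T=\{\eta_f:f\in\cG'_T,\ \xi_f=\xi\}
\]
has measure bounded below.

Let $R_0$ be the diameter of $\{x_f:f\in\cG\}$, and take $R$ from Lemma~\ref{lem:cones}. Choose a maximal family $f^i\in\cG'_T$ with $\xi_{f^i}=\xi$ whose points $y_i=f^i(Tu)$ are more than $R$ apart. The corresponding cones are disjoint. By maximality, each $\eta\in E_T$ satisfies $b_\eta(y_i)\le C-T$ for some $i$. So \eqref{eq:shadow} gives $\sigma(E_T)\le CNe^{-\delta T}$.
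\end{proof}

\subsection{Flats fill the cones}
For a block $\cG'$, put $Z(\cG')=\{(\xi_f,\eta_f):f\in\Gamma\cG'\}$.

\begin{proposition}\label{prop:fill}
Let $\cG'$ be a block. For almost every $f\in\cG'$ the following hold.
\begin{enumerate}
\item[(a)] $(\xi_f,z)\in Z(\cG')$ for $\sigma$-almost every $z\in U(f)$.
\item[(b)] Every $p\in U(f)\cap\Omega$ is joined to $\xi_f$ by a line, and $P(\xi_f,p)$ is a $k$-flat within distance $1$ of $x_f$ whose boundary lies in $\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $J(\xi)=\{z:(\xi,z)\notin Z(\cG')\}$. If (a) fails, there are $j>0$ and a block $\cG''\subset\cG'$ such that
\[
\sigma_{x_f}\bigl(U(f)\cap J(\xi_f)\bigr)\ge j\qquad(f\in\Gamma\cG'').
\]
Apply Lemma~\ref{lem:branching} to $\cG''$, and write $y_i=f^i(Tu)$ and $U_i=U(f^i_{Tu})$. Define $\psi_T(z)=e^{-\delta(b_z(y_i)+T)}$ for $z\in U_i$, and $\psi_T=0$ outside the cones. These functions are uniformly bounded, because $d(o,y_i)\le T+C$. Moreover,
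\[
\int_{J(\xi)}\psi_T\,d\sigma=e^{-\delta T}\sum_i\sigma_{y_i}\bigl(U_i\cap J(\xi)\bigr)\ge cj.
\]
By the reverse Fatou lemma, some $z\in J(\xi)$ has $\limsup\psi_T(z)>0$. So there are $T_n\to\infty$ and $g^n\in\cG''$ with $\xi_{g^n}=\xi$ and $b_z(g^n(T_nu))+T_n\le C$.

The functions $t\mapsto b_z(g^n(tu))+t$ are nondecreasing. A limit $g\in\cG''$ of the $g^n$ therefore satisfies $b_z(g(tu))+t\le C$ for all $t\ge0$. The slope of this function tends to $1-\cos|z,\eta_g|$, so $z=\eta_g$. This contradicts $z\in J(\xi)$ and proves (a).

A point $p\in U(f)\cap\Omega$ is a limit of points $z$ as in (a). The flats $P(\xi_f,z)$ meet $B(x_f,1)$ by Lemma~\ref{lem:cones}, and their boundaries lie in $\Lambda$ by Lemma~\ref{lem:retraction}. Passing to a limit flat and using Lemma~\ref{lem:asymptotic}(a) proves (b).
\end{proof}

The set $V(\xi)=\{z:|\xi,z|>\pi-\varepsilon\}$ is open. Say that $\xi$ is \emph{full} for $\cG'$ if $(\xi,z)\in Z(\cG')$ for almost every $z\in V(\xi)$, and $P(\xi,p)$ is a $k$-flat with boundary in $\Lambda$ for every $p\in V(\xi)\cap\Omega$. This property is $\Gamma$-invariant.

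\begin{corollary}\label{cor:product}
\begin{enumerate}
\item[(a)] For almost every $f$ in a block $\cG'$, the point $\xi_f$ is full for $\cG'$.
\item[(b)] $\sigma\otimes\sigma$-almost every antipodal pair lies in $Z(\cG)$, and $\Gamma$ acts ergodically on these pairs.
\item[(c)] There are $R,c>0$ such that each $q\in\Omega$ admits a compact set $O(q)\subset\Omega$ with $\sigma(O(q))\ge c$, for which every $P(q,p)$, $p\in O(q)$, is a $k$-flat meeting $B(o,R)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For almost every $f$, there are arbitrarily large $t$ at which $f_{-tu}$ is a translate of a map satisfying Proposition~\ref{prop:fill}. Since $\angle_{f(-tu)}(\xi_f,z)\to|\xi_f,z|$, the cones at these times cover $V(\xi_f)$. This proves (a).

Choose a block $\cG''\subset\cG'$ on which every $\xi_f$ is full for $\cG'$. The time reversal of Proposition~\ref{prop:fill}(a), applied to $\cG''$, gives an open set meeting $\Omega$ in which almost every point is full for $\cG'$. Its translates cover $\Omega$ by minimality. So almost every antipodal pair lies in $Z(\cG')$. Given an invariant Borel set of pairs, either it or its complement contains some $Z(\cG')$. This proves (b).

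For (c), take a block of small diameter on which the time reversal of Proposition~\ref{prop:fill}(b) holds. Its backward cones contain a common open set meeting $\Omega$. For $q\in\Omega$ in this open set, let $O(q)$ be the set of forward endpoints of the block. Finitely many translates of the open set cover $\Omega$.
\end{proof}

\section{Apartments in the limit set}\label{sec:apartments}

Apply Lemma~\ref{lem:branching} to a block on which every $\xi_f$ is full for $\cG$. This gives $f\in\cG$ such that $\xi=\xi_f$ is full and has the branching property of that lemma. We fix this $f$ and write $\eta=\eta_f$, $F=F_f$ and $S=\partial F$. We identify $S$ with the unit sphere of $\R^k$, and put $\Omega_S=\Omega\cap S$ and $\rho=r_\xi$. Minimality gives $\Omega\subset\Lambda$.

\subsection{The distance to the support}
For $z\in\Lambda$ put
\[
\theta(z)=\min_{p\in\Omega}|z,p|,\qquad\Theta(z)=\sup_{p\in\Omega}|z,p|.
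\]
Both functions are $\Gamma$-invariant and lower semicontinuous.

\begin{lemma}\label{lem:theta}
A point of $\Lambda$ which is antipodal to a point of $\Omega$ lies in $\Omega$. Moreover, $\theta+\Theta=\pi$ on $\Lambda$. In particular, $\theta$ is continuous and is preserved by limit maps.
\end{lemma}

\begin{proof}
Let $z\in\Lambda$ be antipodal to $p\in\Omega$. Consider the limits of $\gamma_no$ over all sequences with $\gamma_n^{-1}o\to z$. They form a nonempty closed invariant set, which lies in $\Omega$ by \eqref{eq:pi} applied to $p$. So it contains $\xi$. For a corresponding sequence, \eqref{eq:pi} gives $\gamma_n^{-1}\eta\to z$, whence $z\in\Omega$.

Thus $\Omega_S=-\Omega_S$. For $z\in S$, the retraction $r_z$ shows that $\theta(z)$ and $\Theta(z)$ may be computed over $\Omega_S$, so their sum is $\pi$. Density of $\Gamma S$ and semicontinuity give $\theta+\Theta\le\pi$ on $\Lambda$. The reverse inequality holds because each $p\in\Omega$ has the antipode $-\rho p\in\Omega$.
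\end{proof}

If $k=1$, then $\Lambda=\Omega$ by Lemma~\ref{lem:retraction}. For the rest of this section assume $k\ge2$.

\subsection{Cells and apartments}
The \emph{cell} of $p\in\Omega$ is
\[
C_p=\{z\in\Lambda:|z,p|=\theta(z)\}.
\]
The cells cover $\Lambda$. If $p,q\in\Omega$ are joined by a line, then Lemma~\ref{lem:theta} and \eqref{eq:parallel} give
\begin{equation}\label{eq:cellflat}
C_p\cup C_q\subset\partial P(p,q).
\end{equation}
A \emph{chart} is an isometric embedding $S\to\Lambda$ which preserves $\theta$. An \emph{apartment} is the image of a chart. Apartments are convex.

\begin{lemma}\label{lem:cells}
\begin{enumerate}
\item[(a)] All pointed cells $(C_p,p)$ are isometric. A limit of pointed isometries $C_\eta\to C_{p_n}$ is an isometry onto a cell. In particular, limit maps take cells isometrically onto cells.
\item[(b)] $\Omega_S$ is finite, and its Voronoi cells in $S$ are the $C_y$, $y\in\Omega_S$. An apartment contains the cell of each of its points in $\Omega$.
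\item[(c)] Antipodal points $p,q\in\Omega$ lie in a unique apartment $A(p,q)$. If two apartments share a cell, the isometry between them which fixes that cell preserves $\theta$ and fixes their intersection.
\end{enumerate}
\end{lemma}

\begin{proof}
By fullness, a point of $\Omega_S$ near $\eta$ is antipodal to $\xi$. So $\eta$ and $\xi$ are isolated in $\Omega_S$. By \eqref{eq:cellflat}, $C_\eta$ and $C_\xi$ are their Voronoi cells in $S$, and each is a neighborhood of its center in $S$.

Let $p\in V(\xi)\cap\Omega$. The sphere $\partial P(\xi,p)$ lies in $\Lambda$ and contains $C_\xi$ and $C_p$. The map $\rho$ fixes $C_\xi$ and sends $p$ to $\eta$. By Lemma~\ref{lem:extension}, it maps this sphere isometrically onto $S$. The inverse $\iota_p$ is a chart which takes $C_\eta$ onto $C_p$. If $p_n\to p$ in $\Omega$, then $\lim\iota_{p_n}$ fixes $C_\xi$ and sends $\eta$ to $p$. It is isometric by the same lemma, and uniqueness of geodesics gives
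\begin{equation}\label{eq:continuity}
\lim\iota_{p_n}=\iota_p.
\end{equation}
The translates of $V(\xi)$ cover $\Omega$, and the isometry group of $C_\eta$ is compact. So (a) follows.

For $y\in\Omega_S$, part (a) gives $C_y=\rho(C_y)\subset S$. Each such cell contains a ball of a fixed radius about $y$, so $\Omega_S$ is finite. A chart maps $C_y$ isometrically into an isometric compact cell, hence onto it. This proves (b).

Let $q,q'\in\Omega$ be antipodal to $p$, and choose $p_n\in\Gamma\xi$ converging to $p$. For large $n$, both $q$ and $q'$ lie in $V(p_n)$. So there are charts $\iota_n,\iota_n'$ which agree on $C_\xi$, send $\xi$ to $p_n$, and send $\eta$ to $q$ and $q'$ respectively. By (a) and Lemma~\ref{lem:extension}, their limits are charts which agree on $C_\xi$. This proves existence and the preservation of $\theta$. An apartment through $p$ and $q$ is the union of $C_p$ and the geodesics from $C_p\setminus\{p\}$ to $q$, so it is unique. Finally, a point of a sphere is determined by its distances to an open set, which gives the last assertion.
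\end{proof}

We often denote a cell by its center. Suppose that cells $y,y'$ of an apartment $A$ share a facet $\tau$, and let $H$ be the great hypersphere of $A$ containing $\tau$. Then
\begin{equation}\label{eq:hull}
\text{an apartment containing $\tau$ and $C_{-y'}$ contains the hemisphere of $A$ bounded by $H$ that contains $y$.}
\end{equation}
Indeed, for $z$ interior to $\tau$, the half circles from $z$ to $-z$ in the open hemisphere enter $C_{-y'}$ before they reach $-z$.

\subsection{The Weyl group}

\begin{lemma}\label{lem:thick}
Let $y\in\Omega_S$ share a facet $\tau$ with $\xi$. There is a typical $g$ with $\xi_g=\xi$ and $y\notin\partial F_g$.
\end{lemma}

\begin{proof}
By \eqref{eq:continuity}, the points $p\in V(\xi)\cap\Omega$ with $y\notin A(\xi,p)$ form an open subset of $\Omega$. By fullness, it suffices to show that this set is nonempty. Suppose instead that every apartment through $\xi$ contains $y$.

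Then every apartment through $y$ contains $\xi$. To see this, let $p$ be its other cell at $\tau$, so that $\rho p\in\{\xi,y\}$. If $\rho p=\xi$, then $p=\xi$, since $\rho$ preserves the distance to $\xi$. If $\rho p=y$, then $p$ is antipodal to $-y$. By \eqref{eq:hull}, $A(p,-y)$ contains $\xi$, and hence $y$. It then has three cells at $\tau$, which is impossible.

Take $f^1,\dots,f^N$ from Lemma~\ref{lem:branching} and put $g^i=f^i_{Tu}$. Let $y_i^*$ be the antipode of $y$ in the apartment $\partial F_{g^i}$, and set
\[
U_i'=\{p\in\Omega:\angle_{x_{g^i}}(y_i^*,p)<\varepsilon'\}.
\]
On $\Omega$, the distance $|p,y|=|r_yp,y|$ takes finitely many values. So for small $\varepsilon'$ every $p\in U_i'$ is antipodal to $y$. Let $p^*$ be the antipode of $\xi$ in $A(y,p)$.

We claim that $p^*\in U(g^i)$ when $\varepsilon'$ is small, uniformly in $i$ and $T$. Otherwise, take counterexamples with $\varepsilon'\to0$ and translate each $g^i$ into $\cG$. Choose charts of $\partial F_{g^i}$ and of $A(y,p)$ which agree on the preimage of $C_y$. The translates of the first charts converge to a chart, since $\cG$ is compact. The translates of $p$ and $y_i^*$ have the same limit, so by Lemma~\ref{lem:extension} the translates of the second charts converge to the same chart. Hence the translates of $p^*$ and $\eta_{g^i}$ have the same limit. This contradiction proves the claim.

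The sets $U_i'$ are therefore pairwise disjoint. Compactness gives $\sigma_{x_{g^i}}(U_i')\ge c$. Put $\alpha=|\xi,y|>0$. Each $p\in U_i'$ satisfies $|p,\xi|=\pi-\alpha$, so $b_p$ has slope at least $-\cos\alpha$ along every line issuing from $\xi$. Thus $\sigma(U_i')\ge ce^{-\delta T\cos\alpha}$, and
\[
\sigma(\partial X)\ge ce^{\delta T(1-\cos\alpha)}
\]
for arbitrarily large $T$. This is impossible.
\end{proof}

\begin{proposition}\label{prop:weyl}
The cells of $S$ are the chambers of a nontrivial finite reflection group $W$.
\end{proposition}

\begin{proof}
Let $y$ and $\tau$ be as in Lemma~\ref{lem:thick}, and let $H\subset S$ be the hypersphere containing $\tau$. That lemma gives a third cell $p$ at $\tau$. Then $r_\xi p=y$ and $r_yp=\xi$, so $p$ is antipodal to both $-y$ and $\eta$. By \eqref{eq:hull} and convexity, $A_1=A(p,-y)$ and $A_2=A(p,\eta)$ meet $S$ in the two hemispheres bounded by $H$. Compose the isometries $S\to A_1\to A_2\to S$ of Lemma~\ref{lem:cells}(c). The result preserves $\theta$, fixes $H$, and sends $y$ to $\xi$. So the reflection in $H$ preserves $\Omega_S$.

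Suppose that $H$ contains an interior point $w$ of a cell $C_z\subset S$. Let $q$ be a cell of $A_1$ containing $w$. Then $r_zq=z$, so $q=z$. Thus $C_z$ lies in the hemisphere $A_1\cap S$, a contradiction.

Let $W$ be generated by the reflections in the facets of $C_\xi$. It permutes $\Omega_S$ and fixes the orthogonal complement of $\Omega_S$, so it is finite. No $W$-translate of a generating mirror meets the interior of a cell. Hence the cells are the chambers of $W$.
\end{proof}

Let $\typ:\Lambda\to C_\eta$ be the composition of $\rho$ with the quotient map $S\to S/W=C_\eta$. It is an isometry on every cell. A map $\Lambda\to C_\eta$ with this property is determined on an apartment by its restriction to one cell, as one sees by crossing facets. Every cell $p$ lies in $A(p,-\rho p)$, which shares a cell with $S$. So such a map is determined by its restriction to $C_\eta$. Consequently,
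\begin{equation}\label{eq:type}
\typ\circ\,r_a=\typ\quad(a\in S),\qquad\typ\circ\,\gamma=h_\gamma\circ\typ\quad(\gamma\in\Gamma),
\end{equation}
where $\gamma\mapsto h_\gamma$ is a homomorphism to the isometry group of $C_\eta$.

\section{Rank rigidity}\label{sec:rigidity}

\subsection{The reducible case}

\begin{proposition}\label{prop:split}
If $k\ge2$ and $W$ acts reducibly on $\R^k$, then alternative \textup{(2)} of Theorem~\ref{thm:rigidity} holds.
\end{proposition}

\begin{proof}
Write $\R^k=V'\oplus V''$ orthogonally, where $V'$ is spanned by an irreducible component of the root system. Both summands are nonzero. Put $D=\typ^{-1}(V')$. The isometries of $C_\eta$ permute the finitely many components, so by \eqref{eq:type} a subgroup $\Gamma_0$ of finite index preserves $D$. Also by \eqref{eq:type}, $r_a(D)\subset V'$ for every $a$. Hence $|z,a|=\pi/2$ for $z\in D$ and $a\in S\cap V''$.

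Let $\mathcal C$ be the family of closed convex sets whose boundary contains $D$. For $x\in F$, let $Y_x$ be the smallest member containing $x$. It lies in the member
\[
Q_x=\{x'\in X:b_a(x')\le b_a(x)\text{ for all }a\in S\cap V''\}.
\]
We claim that $Y_x$ is minimal in $\mathcal C$. Let $Y\subset Y_x$ be a member, and let $E=F\cap Q_x$ be the flat through $x$ in the direction $V'$. The distance to $Y$ is bounded on $E$, hence constant, so $Y$ contains a flat $E'$ parallel to $E$. The points of $E'$ minimize $b_a+b_{-a}$ for all $a$ in $S\cap V'$ and in $S\cap V''$. Splitting successively along an orthonormal basis shows that they lie on flats parallel to $F$. Thus $E'\subset F\cap Q_x=E$, so $x\in Y$. This proves the claim.

The rest is the standard argument for minimal convex sets \cite{Le}. If $Y,Y'$ are minimal members, then $\dist(\cdot,Y')$ is constant on $Y$, because its nonempty sublevel sets belong to $\mathcal C$. By the sandwich lemma \cite[II.2.12]{BH}, their convex hull is a product of $Y$ and an interval, with minimal slices. The composition of the projections around three minimal members is an isometry of bounded displacement. Its displacement is constant, again by minimality. If the constant were positive, the isometry would translate a line, contrary to the consistency of projections between three parallel lines \cite[II.2.15]{BH}. So the union of the minimal members is a convex product $Y_x\times Y^*$, and $\Gamma_0$ preserves its closure and the splitting. The first factor contains $E$. The second is unbounded, since $\dist(Q_x,Q_{x'})\ge d(x,x')$ when $x,x'\in F$ differ by a vector of $V''$.
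\end{proof}

\subsection{The irreducible case}
Assume that $k\ge2$ and that $W$ is irreducible on $\R^k$. The cells are simplices, and the midpoint of two adjacent centers in an apartment lies in their common facet. A \emph{half} is a hemisphere of an apartment bounded by a wall.

Two cells $p,p'$ with a common facet $\tau$ are \emph{strongly adjacent} if $|p,p'|=2\dist(p,\tau)$, as is the case inside an apartment. A cell is \emph{isolated at} $\tau$ if it is strongly adjacent to every other cell at $\tau$. We must show that all cells are isolated. Irreducibility is needed here: the statement fails for a product in which a rank one factor contains flats.

If $g$ is typical and $\partial F_g$ is an apartment, then each of its cells $y$ is isolated at all its facets. Indeed, the retraction $r_y$ onto $\partial F_g$ sends any other cell at a facet of $y$ to the neighbor of $y$, and it preserves the distance to $y$. By Lemma~\ref{lem:thick}, each facet of $C_\xi$ therefore has at least three isolated cells.

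\begin{lemma}\label{lem:exchange}
Let $D$ be a half with boundary $H$, let $\tau\subset H$ be a facet, and let $p_1$ be the cell of $D$ at $\tau$. If $p$ is strongly adjacent to $p_1$ at $\tau$, then some apartment contains $D$ and $p$.
\end{lemma}

\begin{proof}
Let $p_2$ be the other cell at $\tau$ in an apartment containing $D$, and let $z$ be the midpoint of $p_1$ and $p_2$. The path from $p$ to $z$, continued through $p_1$ to $-p_2$, is a local geodesic of length $\pi$. So $p$ and $-p_2$ are antipodal, and $A(p,-p_2)$ contains $D$ by \eqref{eq:hull}.
\end{proof}

A half with boundary $H$ is determined by its cell at any one facet in $H$. By the lemma, two such halves form an apartment if and only if their cells at one facet in $H$, or equivalently at all of them, are strongly adjacent.

\begin{lemma}\label{lem:halves}
Every facet $\tau$ has at least three isolated cells. If $H$ is a wall containing $\tau$, then every cell at $\tau$ lies in a half with boundary $H$.
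\end{lemma}

\begin{proof}
The second assertion holds whenever $\tau$ has an isolated cell $p_0$. Lemma~\ref{lem:exchange} first gives a half with boundary $H$ through $p_0$, and then one through any other cell at $\tau$. So the lemma holds for the facets of $C_\xi$.

In general, translate $\tau$ to a facet of a cell $p$ antipodal to $\xi$. Let $H_0$ be the wall of $A(\xi,p)$ through $\tau$, and let $\tau'\subset C_\xi$ be the opposite facet. Let $y$ be the neighbor of $\xi$ across $\tau'$ in $S$. Any cell $p'$ at $\tau$ has $\rho p'\in\{\eta,-y\}$, so it is antipodal to $\xi$ or to $y$. The corresponding apartment contains $\tau$ and $\tau'$, hence $H_0$. Thus every cell at $\tau$ lies in a half with boundary $H_0$. The three isolated cells at $\tau'$ give three halves, each of which forms an apartment with every other half with boundary $H_0$. Their cells at $\tau$ are isolated.
\end{proof}

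Consequently, for any half $D$,
\begin{equation}\label{eq:transport}
\text{if the cell of $D$ at one boundary facet is isolated there, the same holds at every boundary facet.}
\end{equation}

\begin{lemma}\label{lem:isolated}
Every cell is isolated at each of its facets.
\end{lemma}

\begin{proof}
By \eqref{eq:transport} along the wall $H_0$ above, it suffices to treat a cell $p\notin S$ at a facet $\tau_0$ of $C_\xi$. By irreducibility, another facet of $C_\xi$ makes an angle $\pi/l$ with $\tau_0$, where $l\ge3$. Let $\upsilon$ be the intersection of the two facets, which is empty if $k=2$.

Form the graph whose vertices are the facets containing $\upsilon$ and whose edges are the cells containing $\upsilon$. Call a path \emph{straight} if consecutive edges are strongly adjacent. Applying Lemma~\ref{lem:exchange} one edge at a time puts a straight path of length $l$ in an apartment. There it fills an angle $\pi$ around $\upsilon$, so it lies in a half whose boundary contains its two end vertices. By \eqref{eq:transport}, its first edge is isolated at the first vertex if and only if its last edge is isolated at the last vertex.

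The half through $p$ bounded by the wall of $S$ through $\tau_0$ gives a straight path $\tau_0,\tau_1,\dots,\tau_l$. Its first edge is $p$, and $\tau_l\subset S$. Continue it along cells of $S$ to $\tau_{l+1},\dots,\tau_{2l-2}$. The extended path is straight, since the cells of $S$ are isolated. By Lemma~\ref{lem:halves}, there is an edge from $\tau_{l-1}$ to a vertex $\tau^*$ which is strongly adjacent to both edges of the path at $\tau_{l-1}$. The paths
\[
\tau_0,\tau_1,\dots,\tau_{l-1},\tau^*\qquad\text{and}\qquad\tau_{2l-2},\tau_{2l-3},\dots,\tau_{l-1},\tau^*
\]
are straight, have length $l$, and end with the same edge. Since $2l-3\ge l$, the second begins with a cell of $S$, which is isolated. So $p$ is isolated at $\tau_0$.
\end{proof}

\begin{proposition}\label{prop:building}
If $k\ge2$ and $W$ is irreducible, then $\Lambda$ is a thick spherical building of type $W$.
\end{proposition}

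\begin{proof}
Let $p,q$ lie in an apartment, and let $q'$ share a facet $\tau$ with $q$. Take the half containing $p$ which is bounded by the wall through $\tau$. By Lemmas~\ref{lem:isolated} and~\ref{lem:exchange}, some apartment contains this half and $q'$. Any two cells are joined by a gallery, since each lies in an apartment which shares a cell with $S$. By induction along the gallery, any two cells lie in a common apartment. With Lemma~\ref{lem:cells}(c), these are the building axioms \cite[\S4.1]{AB}. The apartments are isometrically embedded, and thickness follows from Lemma~\ref{lem:halves}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigidity}}
\begin{proof}
The assertion about parallel sets follows from Corollary~\ref{cor:product}(b). If $k\ge2$, apply Propositions~\ref{prop:split} and~\ref{prop:building}.

If $k=1$, then $F$ is a rank one line, and (R2) gives $\gamma_n$ with $\gamma_no\to\eta$ and $\gamma_n^{-1}o\to\xi$. By the closing lemma \cite[III.3.1--III.3.2]{Ba95}, for large $n$ the element $\gamma_n$ has an axis which meets a fixed ball and whose endpoints tend to $\xi$ and $\eta$. These axes converge to $F$. Since rank is upper semicontinuous, they eventually have rank one.
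\end{proof}

\section{Measures of maximal entropy}\label{sec:entropy}

We use two results of Liu and Liu whose proofs require only $K\le0$ and $\delta<\infty$. First, every invariant probability has entropy at most $\delta$ \cite[Proposition~3.1]{LL}.

The second concerns return labels. Let $\nu$ be invariant, and let $A$ be a compact subset of an evenly covered chart of $T^1M$, with $\nu(A)>0$. Fix a lift $\widetilde A$ over a ball $B(o,D)$. For $T>0$, give $v\in A$ the label $(n,\gamma)$, where $n$ is its first return time to $A$ under $\phi^T$ and $\phi^{nT}\widetilde v\in\gamma\widetilde A$. By Kac's formula and finiteness of $\delta$, the label partition has finite entropy. Let $s_n$ be the conditional probability in $A$ of return time $n$, and let $M_{n,T}$ be the number of labels of positive mass with that return time. If $\nu$ is ergodic, there are arbitrarily large $T$ for which
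\begin{equation}\label{eq:labels}
T\,h_\nu(\phi^1)\le\log2+\nu(A)\sum_ns_n\log M_{n,T},\qquad\nu(A)\sum_nns_n=1.
\end{equation}
This is \cite[Lemma~4.5 and the discussion following it]{LL}.

\subsection{Entropy of the BMS measure}

\begin{lemma}\label{lem:lower}
$h_{\bar m}(\phi^1)=\delta$.
\end{lemma}

\begin{proof}
Take $\nu=\bar m$ and $T=1$, and let $\mathcal P_j$ be the partition of $A$ by the labels of the first $j$ returns. On one of its atoms, the total return time $t$ and the total deck transformation $\gamma$ are fixed. The forward endpoints of the lifted vectors satisfy $b_\eta(\gamma o)\le2D-t$. By \eqref{eq:shadow} and \eqref{eq:bms}, the atom has measure at most $Ce^{-\delta t}$.

Hence the entropy of $\mathcal P_j$ is at least $\delta j\bar n-C$, where $\bar n$ is the mean return time. By Abramov's formula, the normalized restriction of $\bar m$ to $\bigcup_{i\in\mathbb Z}\phi^iA$ has entropy at least $\delta$. We may choose $A$ inside any $\phi^1$-invariant set of positive measure. So almost every ergodic component has entropy at least $\delta$, and the upper bound gives equality.
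\end{proof}

\subsection{Endpoints of maximizing measures}

\begin{proposition}\label{prop:ac}
If $\nu$ is ergodic and has entropy $\delta$, then the distribution of the forward endpoint under its lift is absolutely continuous with respect to $\sigma$.
\end{proposition}

\begin{proof}
By recurrence, the endpoints lie in $\Lambda$ almost everywhere. By ergodicity, $\theta(v^-)$ is almost everywhere equal to a constant $\alpha$. Choose $A$ as above on which both statements hold.

Fix $n$ and put $t=nT$. For each label $(n,\gamma)$, choose a line $\ell$ realizing it, so that $\ell(0)\in B(o,D)$ and $\ell(t)\in B(\gamma o,D)$. Choose $q\in\Omega$ with $|q,\ell^-|=\alpha$, and put $O_\gamma=\gamma O(\gamma^{-1}q)$, in the notation of Corollary~\ref{cor:product}(c). By Lemma~\ref{lem:theta}, every $p\in\Omega$ satisfies $|p,\ell^-|\le\pi-\alpha$. So $b_p$ has slope at least $-\cos\alpha$ along $\ell$. Since $\sigma_{\gamma o}(O_\gamma)\ge c$, we obtain
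\begin{equation}\label{eq:mass}
\sigma(O_\gamma)\ge ce^{-\delta t\cos\alpha}.
\end{equation}

Let $p\in O_\gamma$. The flat $P(q,p)$ passes within $R+D$ of $\ell(t)$. Its boundary contains $\ell^-$; this is clear if $\alpha=0$, and otherwise $k\ge2$ and \eqref{eq:cellflat} applies. The flat therefore contains a line issuing from $\ell^-$ which stays within $R+D$ of $\ell$ on $[0,t]$. The forward endpoint $z$ of this line equals $p$ if $\alpha=0$. Otherwise $z\in C_p$, because $\partial P(q,p)=A(q,p)$. In both cases $\gamma o$ lies at bounded distance from the point at time $t$ on the ray from $o$ to $z$.

A cell is covered by $Ct^{k-1}$ angular balls of radius $1/t$. So each $p$ belongs to at most $Ct^{k-1}$ of the sets $O_\gamma$, and \eqref{eq:mass} gives $M_{n,T}\le Ct^{k-1}e^{\delta t\cos\alpha}$. Letting $T\to\infty$ in \eqref{eq:labels} yields $\delta\le\delta\cos\alpha$. Thus $\alpha=0$.

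Now $z=p$, so the sets $O_\gamma$ have bounded overlap. If the proposition fails, we can choose $A$ so that the compact set $K$ of forward endpoints of $\widetilde A$ is $\sigma$-null. For $p\in O_\gamma$, the rays from $o$ to $p$ and to $\ell^+\in K$ are at bounded distance at time $t\ge T$. So $O_\gamma$ lies in the $C/T$-neighborhood of $K$ for the angle at $o$. The measure $\epsilon_T$ of this neighborhood tends to zero, and
\[
M_{n,T}\le C\epsilon_Te^{\delta nT}\qquad(n\ge1).
\]
Then \eqref{eq:labels} gives $0\le\log2+\nu(A)\log(C\epsilon_T)$, which is false for large $T$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:entropy}}
\begin{proof}
By Lemma~\ref{lem:lower} and the upper bound, $\bar m$ has maximal entropy. Its endpoint class is that of $\sigma\otimes\sigma$ on joined pairs, which is ergodic by Corollary~\ref{cor:product}(b). Almost every ergodic component of a measure of maximal entropy again has maximal entropy. It therefore suffices to show that an ergodic $\nu$ of entropy $\delta$ gives no mass to the vectors with endpoints in a $\Gamma$-invariant $\sigma\otimes\sigma$-null Borel set $N$. We also write $N$ for this set of vectors.

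For $m$-almost every $w$, the forward orbit of $w$ equidistributes to an ergodic probability $m_w$ with $m_w(N)=0$. By Corollary~\ref{cor:product}(c) and Fubini's theorem, $\sigma$-almost every boundary point is the forward endpoint of a lift of such a $w$. Proposition~\ref{prop:ac} thus gives such a $w$ and a $\nu$-generic vector $v$ whose lifts are forward asymptotic.

Consider the time averages of this pair of lifts in $(T^1X\times T^1X)/\Gamma$. They are tight, since their marginals converge to probabilities and the two base points stay at bounded distance. Any limit is an invariant joining of $\nu$ and $m_w$. It is carried by pairs of lines at bounded distance for all time, and such lines have the same endpoints. Hence $\nu(N)=m_w(N)=0$.

If $k=1$, almost every endpoint pair determines a single line. A measure of maximal entropy is then absolutely continuous with respect to $m$, and it equals $\bar m$ by ergodicity.
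\end{proof}

\end{document}
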